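\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\define}[1]{{\bf #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rwe}{h_{RW}(G,\mu)}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\join}{\curlyvee}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Entropy and the first $\ell^2$-Betti number]{Furstenberg entropy and the first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which numbers occur as the Furstenberg entropy of an ergodic stationary action. On a finitely generated group with positive first $\ell^2$-Betti number, and for any generating measure with finite first moment, we show that all numbers between zero and the random walk entropy occur. This extends theorems of Bowen and of Hartman and Yadin from free groups to a class that contains simple groups and torsion groups.

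The proof rests on two general results. The first is that Furstenberg entropy is subadditive on the ergodic components of joinings. It implies that, on any countable group, there is no entropy gap exactly when an initial interval of values is realized or there are boundaries of arbitrarily small positive entropy. The second is that on a non-amenable group, the limits along the walk of the translates of any one non-trivial function of finite $p$-energy generate the Poisson boundary.

We also obtain full realization for lamplighter groups over an arbitrary base, and an initial interval for groups with non-zero first cohomology in a non-amenable representation.
\end{abstract}

\maketitle

\section{Introduction}

The {\em Furstenberg-entropy realization problem} asks which numbers are entropies of ergodic stationary actions of a given group. We give a way of producing intervals of such numbers that makes no use of subgroups, and apply it to groups with positive first $\ell^2$-Betti number. This extends the theorems of Bowen \cite{Bowen} and of Hartman and Yadin \cite{HY} on free groups. The same method treats lamplighter groups over any base, and gives a dichotomy that holds on every countable group. We begin with the definitions.

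Let $G$ be a countable group. Throughout, $\mu$ is a probability measure on $G$ which has finite Shannon entropy and is \define{generating}, meaning that its support generates $G$ as a semigroup. A \define{stationary space} is a standard Borel $G$-space $X$ with a probability measure $\nu$ such that $\sum_g\mu(g)g\nu=\nu$. Its \define{Furstenberg entropy} is
$$ h_\mu(X)=\sum_{g\in G}\mu(g)\int_X\log\frac{dg\nu}{d\nu}\,dg\nu . $$
This number vanishes exactly when $\nu$ is invariant. By \cite{KV} it is at most the random walk entropy $\rwe=\lim\frac1nH(\mu^n)$, and this bound is attained by the Poisson boundary. We follow the terminology of \cite{HY}.

\begin{definition}
A number is \define{realized} if it is the entropy of an ergodic stationary space. The pair $(G,\mu)$ has \define{no gap} if arbitrarily small positive numbers are realized. It admits a \define{full realization} if all of $[0,\rwe]$ is realized.
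\end{definition}

Groups with property (T) always have a gap \cite{Nevo}, and so do some groups without it \cite{BHT2}. Free groups admit a full realization \cite{Bowen,HY,BZ}. The proofs of this fact use random subgroups whose Schreier graphs are built from trees. Our main result replaces freeness by an analytic condition.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group whose first $\ell^2$-Betti number is positive, and let $\mu$ be a generating probability measure on $G$ with finite first moment. Then $(G,\mu)$ admits a full realization.
\end{theorem}

The measure need not be symmetric. The theorem applies to all groups with infinitely many ends, to surface groups of genus at least two, and to all groups of deficiency at least two. It also applies to the simple groups of Osin and Thom \cite{OT}, and to the torsion groups of L\"uck and Osin \cite{LO}. So neither free quotients nor free subgroups are needed.

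To reach the top of the interval we have to identify the Poisson boundary, and these groups come with no geometric boundary to compare it with. We identify it analytically. Fix a finite symmetric generating set $S$, and let $\Dir^p(G)$ be the space of functions $f:G\to\R$ of finite $p$-energy,
$$ \sum_{x\in G}\sum_{s\in S}|f(xs)-f(x)|^p<\infty . $$
We write $Z_n$ for the position of the $\mu$-random walk at time $n$.

\begin{theorem}\label{thm:dirichlet}
Let $G$ be a finitely generated non-amenable group, let $\mu$ be a generating probability measure with finite first moment, and let $f\in\Dir^p(G)$ with $1<p<\infty$. Then the limits
$$ F_x=\lim_{n\to\infty}f(xZ_n),\qquad x\in G, $$
exist almost surely. If $f\notin\ell^p(G)+\R$, then the law of $(F_x)_{x\in G}$ on the shift space $\R^G$ is the Poisson boundary of $(G,\mu)$.
\end{theorem}

In particular, if a Cayley graph carries one non-constant harmonic function of finite energy, then the boundary values of its translates account for all bounded harmonic functions.

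Hartman and Yadin \cite{HY} raise the problem of describing the pairs $(G,\mu)$ with no gap. Our next result shows that there are only two ways in which this can happen. Recall that a \define{$\mu$-boundary} is a factor of the Poisson boundary.

\begin{theorem}\label{thm:dichotomy}
Let $G$ be any countable group, and let $\mu$ be generating and of finite entropy. Then $(G,\mu)$ has no gap if and only if at least one of the following holds.
\begin{enumerate}
\item All numbers in some interval $[0,c]$, $c>0$, are realized.
\item There are $\mu$-boundaries of arbitrarily small positive entropy.
\end{enumerate}
If $(G,\mu)$ has no gap and the Poisson boundary has no proper non-trivial factor, then $(G,\mu)$ admits a full realization.
\end{theorem}

The first alternative follows from a cohomological condition. An orthogonal representation $\pi$ is \define{non-amenable} \cite{Bekka} if $\pi\otimes\pi$ has no almost invariant vectors. A \define{cocycle} is a map $b$ from $G$ to the Hilbert space of $\pi$ with $b(gh)=b(g)+\pi(g)b(h)$.

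\begin{theorem}\label{thm:cohomology}
Let $b$ be a cocycle of a countable group $G$ in a non-amenable representation. Assume that $b$ is not a coboundary and that $\sum_g\mu(g)\|b(g)\|^2<\infty$. Then all numbers in some interval $[0,c]$, $c>0$, are realized.
\end{theorem}

For finitely generated $G$, the integrability condition holds whenever $\mu$ has finite second moment. Since a countable group fails property (T) exactly when it has a cocycle which is not a coboundary, Theorem \ref{thm:cohomology} is a partial converse to Nevo's theorem.

Full realization for lamplighter groups is proved in \cite{HY} when the walk on the base is Liouville. Under a first moment condition we remove that assumption.

\begin{theorem}\label{thm:lamplighter}
Let $A$ and $Q$ be non-trivial finitely generated groups, and let $\mu$ be a generating probability measure with finite first moment on $G=\bigoplus_QA\rtimes Q$. Then $(G,\mu)$ admits a full realization.
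\end{theorem}

For example, the base may be $SL_3(\Z)$, which itself has a gap.

\subsection{Joining small actions}

All our realization results come from one principle. If $(Y,\eta)$ is a stationary space, the measures $Z_n\eta$ converge almost surely to a random measure on $Y$. The law of this limit is a $\mu$-boundary, which we denote by $\partial Y$. One can think of a point of $Y$ as a noisy observation of a point of $\partial Y$. The entropy of $Y$ may be much smaller than that of $\partial Y$.

\begin{prop}\label{prop:principle}
Let $Y_1,Y_2,\ldots$ be ergodic stationary spaces such that $h_\mu(Y_j)\to0$. Then every $t$ with $0\le t<\limsup_jh_\mu(\partial Y_j)$ is realized.
\end{prop}

Repeated independent observations eventually determine the point of $\partial Y$. If each observation adds only a little entropy, we can stop just below any prescribed value. Two difficulties arise.

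\begin{itemize}
\item Furstenberg entropy is a mutual information, and mutual information is not subadditive: two observations together may reveal what neither reveals alone.
\item The space of several observations need not be ergodic. So a bound is needed on almost every ergodic component, and a bound on average is not enough.
\end{itemize}

Theorem \ref{thm:subadditive} deals with both. It says that almost every ergodic component of the natural joining of $X$ and $Y$ has entropy at most $h_\mu(X)+h_\mu(Y)$.

To construct the spaces $Y_j$ we start from a cocycle $b$, take the coordinatewise limit of $b(Z_n)$, and add Gaussian noise of large variance. It then remains to show that this limit generates the Poisson boundary. In the setting of Theorem \ref{thm:dirichlet} the limit is a random function on $G$. It is large at $Z_n$ with probability bounded below, and it is large at only polynomially many points of a ball of radius $O(n)$. This locates the walk well enough for Kaimanovich's entropy criterion.

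\subsection{Related results}

The study of the set of entropy values goes back to Nevo and Zimmer \cite{NZ}. On free groups, full realization is due to Bowen \cite{Bowen} for the simple random walk, to Hartman and Yadin \cite{HY} for finitely supported measures, and to Brieussel and Zheng \cite{BZ} for measures with finite entropy and finite logarithmic moment; see also \cite{BO}. Virtually free groups are treated in \cite{HT,RGY}. Brieussel and Zheng also determine the realized values for $SL_d(\R)$, and for its lattices with Furstenberg discretizations. For free groups and surface groups, and measures with an exponential moment, Dodds and Furman \cite{DF} realize an initial interval by $\mu$-boundaries. Note that on free groups the moment assumption of \cite{BZ} is weaker than ours. We do not know whether the moment assumption in Theorem \ref{thm:main} can be removed.

The model for Theorem \ref{thm:subadditive} is the inequality $h(p+\eps)\le h(p)+h(\eps)$ for intersectional invariant random subgroups, from the proof of \cite[Proposition 3.3]{HY}. There it follows from the subadditivity of Shannon entropy on coset spaces. The joining that we use is the one of Furstenberg and Glasner \cite{FG}.

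For nonsingular actions that are not required to be stationary, failure of property (T) already gives small entropy values \cite{BHT1}, and in fact all positive values \cite{Danilenko}. Nonsingular actions are constructed from $\ell^2$-cocycles by Vaes and Wahl \cite{VW}, and from general cocycles by Arano, Isono and Marrakchi \cite{AIM}. Our small actions are the affine Gaussian actions of \cite{AIM}, with the Gaussian measure replaced by a random translate of it. Such translates underlie Shamov's approach to multiplicative chaos \cite{Shamov}.

For $p=2$ and reversible walks, convergence of finite energy functions along the walk is due to Ancona, Lyons and Peres \cite{ALP}. Gournay \cite{Gournay} uses boundary values to relate $\ell^p$-cohomology to harmonic functions. The new assertion in Theorem \ref{thm:dirichlet} is that the limits generate the whole Poisson boundary. Non-elementary hyperbolic groups satisfy its hypothesis for large $p$ \cite{BP}. For these groups, and more generally for groups with non-trivial Floyd boundary, the Poisson boundary is known from geometric arguments \cite{Kaimanovich,Karlsson}.

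\section{Preliminaries}

\subsection{Stationary spaces}

Let $\omega=(g_1,g_2,\ldots)$ be a sequence of independent elements with law $\mu$. We write $\omega_n=(g_1,\ldots,g_n)$ and $Z_n=g_1\cdots g_n$, and we let $T$ be the shift on sequences.

Shannon entropy, mutual information and relative entropy are denoted by $H$, $I$ and $D$. We use the chain rule, the data processing inequality, and the continuity of $I$ along increasing sequences of $\sigma$-algebras \cite{Gray}. We also use two facts from \cite[Section 1.4]{DE}. Relative entropy, and hence mutual information, is lower semi-continuous under weak convergence on Polish spaces. For probability measures $P,\tilde P$ and a function $R\ge0$ with $\log R\in L^1(P)$,
\begin{equation}\label{eq:DV}
\int\log R\,dP\le D(P\,\|\,\tilde P)+\log\int R\,d\tilde P .
\end{equation}

Every stationary space $(X,\nu)$ has a measurable family of \define{limit measures} $\nu_\omega$, which satisfy
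\begin{equation}\label{eq:limit}
\E[\nu_\omega]=\nu,\qquad \nu_\omega=g_1\nu_{T\omega}\quad\text{a.s.};
\end{equation}
see \cite[Section 2]{BS}. These identities give $\E[\nu_\omega\mid\omega_n]=Z_n\nu$. Hence $\nu_\omega(E)=\lim Z_n\nu(E)$ a.s.\ for each Borel set $E$, so \eqref{eq:limit} determines the family.

A \define{sample} of $X$ is a random point $x$ whose conditional law given $\omega$ is $\nu_\omega$. Factor maps send samples to samples. We put $x_k=Z_k^{-1}x$. By \eqref{eq:limit},
\begin{equation}\label{eq:markov}
(T^k\omega,x_k)\text{ is independent of }\omega_k\text{ and has the law of }(\omega,x).
\end{equation}
The conditional law of $x$ given $g_1$ is $g_1\nu$. Together with \eqref{eq:markov} and the chain rule, this gives
\begin{equation}\label{eq:information}
h_\mu(X)=I(g_1;x),\qquad I(\omega_n;x)=n\,h_\mu(X).
\end{equation}
In particular, passing to a factor does not increase the entropy.

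We collect the standard facts on ergodicity that we need.

\begin{lemma}\label{lem:ergodic}
Let $(X,\nu)$ be a stationary space, and let $E$ be an invariant set with $\nu(E)>0$.
\begin{enumerate}
\item The measure $\nu(\cdot\mid E)$ is stationary, with limit measures $1_E\nu_\omega/\nu(E)$.
\item The ergodic component $z$ of a sample $x$ is independent of $\omega$. Conditionally on $z$, the point $x$ is a sample of that component. Consequently, the entropy of a stationary space is the average of the entropies of its ergodic components.
\item If $X$ is an extension of an ergodic stationary space $X'$, then so are $(X,\nu(\cdot\mid E))$ and almost every ergodic component of $X$.
\item The inverse limit of a tower of ergodic stationary spaces $X_j$ is ergodic, and its entropy is $\lim h_\mu(X_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nu_\omega(E)=\lim Z_n\nu(E)=\nu(E)$, and (1) follows from \eqref{eq:limit}. Let $\nu=\int\nu^z\,d\rho(z)$ be the ergodic decomposition. By (1), almost every $\nu^z$ is stationary. The conditional law of $x$ given $\omega_n$ is $\int Z_n\nu^z\,d\rho(z)$, and $Z_n\nu^z$ is carried by the component $z$. This proves the first two claims of (2). The last one follows from $I(g_1;x)=I(g_1;x\mid z)$.

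An ergodic stationary measure is an extreme point of the set of stationary measures \cite[Corollary 2.7]{BS}. So in (3), the measure $\nu(\cdot\mid E)$ projects to the measure of $X'$. As this holds for every $E$, it holds for almost every component. In (4), it follows that $\nu(\cdot\mid E)$ and $\nu$ agree on every $X_j$, so that $\nu(E)=1$. The entropies converge by \eqref{eq:information}.
\end{proof}

\subsection{Joinings and boundaries}

The \define{joining} $X\join Y$ of stationary spaces $(X,\nu)$ and $(Y,\eta)$ is $X\times Y$, with the diagonal action and the measure $\E[\nu_\omega\otimes\eta_\omega]$. It is stationary, and its limit measures are $\nu_\omega\otimes\eta_\omega$. Thus a sample of $X\join Y$ consists of samples of $X$ and of $Y$ which are conditionally independent given $\omega$.

A stationary space is a $\mu$-boundary exactly when its limit measures are point masses. In other words, its sample is a function $\xi(\omega)$ with $\xi(\omega)=g_1\xi(T\omega)$. Such a space is ergodic, since for invariant $E$ we have $\nu(E)=\nu_\omega(E)\in\{0,1\}$.

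For any stationary space $(Y,\eta)$, the function $\xi(\omega)=\eta_\omega$ is of this kind, and it defines the $\mu$-boundary $\partial Y$. A sample of $Y$ is conditionally independent of $\omega$ given $\eta_\omega$. Therefore
\begin{equation}\label{eq:partial}
h_\mu(Y)\le I(g_1;\eta_\omega)=h_\mu(\partial Y).
\end{equation}

\subsection{Random walk entropy}

We use two classical results \cite{Derriennic,KV}. First, $-\frac1n\log\mu^n(Z_n)\to\rwe$ almost surely. Second, a $\mu$-boundary whose entropy equals $\rwe$ is the Poisson boundary. The next lemma is a form of Kaimanovich's criterion \cite{Kaimanovich}.

\begin{lemma}\label{lem:criterion}
Let $(B,\nu)$ be a $\mu$-boundary with sample $\xi$, and let $\delta>0$. Suppose that $\Gamma_n(\xi)\subset G$ are sets depending measurably on $\xi$, with $|\Gamma_n(\xi)|\le e^{\delta n}$ for all large $n$, and that
$$ \limsup_{n\to\infty}\Pr[Z_n\in\Gamma_n(\xi)]>0 . $$
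Then $h_\mu(B)\ge\rwe-\delta$.
\end{lemma}

\begin{proof}
Put $p_n(g)=\Pr[Z_n=g\mid\xi]=\mu^n(g)\frac{dg\nu}{d\nu}(\xi)$. By the ergodic theorem for $T$,
$$ \frac1n\log\frac{dZ_n\nu}{d\nu}(\xi)=\frac1n\sum_{k=0}^{n-1}\log\frac{dg_{k+1}\nu}{d\nu}(\xi(T^k\omega))\longrightarrow h_\mu(B)\quad\text{a.s.} $$
So $-\frac1n\log p_n(Z_n)\to\rwe-h_\mu(B)$. If this limit exceeded some $\delta'>\delta$, we would have
$$ \Pr[Z_n\in\Gamma_n(\xi)]\le e^{\delta n}e^{-\delta'n}+\Pr[p_n(Z_n)>e^{-\delta'n}]\longrightarrow0 . \qedhere $$
\end{proof}

\section{Joinings of small actions}

In this section $G$ is any countable group, unless stated otherwise.

\subsection{Subadditivity of the entropy along joinings}

\begin{theorem}\label{thm:subadditive}
Let $(X,\nu)$ and $(Y,\eta)$ be ergodic stationary spaces. Then almost every ergodic component of $X\join Y$ has entropy at most $h_\mu(X)+h_\mu(Y)$.
\end{theorem}

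The idea is to use $y$, in addition to $x$, to predict the increments of the walk one at a time. If $y$ is replaced by an unrelated point of $Y$, the same prediction rule gains nothing. So the gain is bounded by the relative entropy between the two situations, and we show that this is at most $nh_\mu(Y)+o(n)$ over $n$ steps.

\begin{proof}
Let $m$ be the measure of $X\join Y$, and let $E$ be an invariant set with $m(E)>0$. By Lemma \ref{lem:ergodic}(2), it suffices to prove the bound for each such measure $m(\cdot\mid E)$. Let $(x,y)$ be a sample of it. By Lemma \ref{lem:ergodic}(3), $x$ and $y$ are samples of $X$ and $Y$. By Lemma \ref{lem:ergodic}(1), their joint conditional law given $\omega$ has density $1_E/m(E)$ with respect to $\nu_\omega\otimes\eta_\omega$. Hence
\begin{equation}\label{eq:finite}
I(x;y\mid\omega)=-\log m(E)<\infty .
\end{equation}

The entropy to be bounded is $I(g_1;x,y)=h_\mu(X)+I(g_1;y\mid x)$. It is therefore enough to show that
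$$ a:=I(g_1;\varphi(y)\mid x)\le h_\mu(Y) $$
for every Borel function $\varphi$ on $Y$ with finitely many values.

Let $\tilde y$ have law $\eta$ and be independent of $(\omega,x)$. Define
$$ u_k=\varphi(Z_k^{-1}y),\qquad\tilde u_k=\varphi(Z_k^{-1}\tilde y), $$
and put $U=(u_0,\ldots,u_{n-1})$ and $\tilde U=(\tilde u_0,\ldots,\tilde u_{n-1})$. Let $P$ and $\tilde P$ be the laws of $(\omega_n,x,U)$ and $(\omega_n,x,\tilde U)$.

{\bf Step I.} We show that $D(P\,\|\,\tilde P)\ge na$.

Let $p(g\mid x)$ and $p(g\mid x,u)$ be the conditional probabilities of $\{g_1=g\}$ given $x$, and given $x$ and $u_0=u$. When $u$ has conditional probability zero given $x$, we set $p(\cdot\mid x,u)=p(\cdot\mid x)$. Consider
$$ R(\omega_n,x,U)=\prod_{k=0}^{n-1}\frac{p(g_{k+1}\mid x_k,u_k)}{p(g_{k+1}\mid x_k)} . $$
By \eqref{eq:markov}, each triple $(g_{k+1},x_k,u_k)$ has the law of $(g_1,x,u_0)$. Since $H(\mu)<\infty$, the function $\log R$ is $P$-integrable, and $\int\log R\,dP=na$.

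Now evaluate $R$ at $(\omega_n,x,\tilde U)$. The triple $(\omega_k,x,\tilde y)$ determines $x_k$, $\tilde u_k$ and the first $k$ factors of the product. By \eqref{eq:markov} and the independence of $\tilde y$, the conditional law of $g_{k+1}$ given this triple is $p(\cdot\mid x_k)$. So the next factor has conditional expectation at most $\sum_gp(g\mid x_k,\tilde u_k)=1$. Hence $\int R\,d\tilde P\le1$, and the claim follows from \eqref{eq:DV}.

{\bf Step II.} We show that $D(P\,\|\,\tilde P)\le nh_\mu(Y)+o(n)$.

The two laws have the same $(\omega_n,x)$-marginal, and $\tilde U$ is conditionally independent of $x$ given $\omega_n$. Thus
$$ D(P\,\|\,\tilde P)=I(U;x\mid\omega_n)+D\big(\mathrm{law}(\omega_n,U)\,\|\,\mathrm{law}(\omega_n,\tilde U)\big). $$
The pairs $(\omega_n,U)$ and $(\omega_n,\tilde U)$ are the images of $(\omega_n,y)$ and $(\omega_n,\tilde y)$ under the same map. By data processing, the second term is at most $I(\omega_n;y)=nh_\mu(Y)$.

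For the first term, note that $U$ is a function of $\omega$ and $y$. By the chain rule and \eqref{eq:finite},
\begin{align*}
I(U;x\mid\omega_n)&\le I(U;T^n\omega\mid\omega_n)+I(U;x\mid\omega)\\
&\le I(U,\omega_n;T^n\omega)-\log m(E).
\end{align*}
The process $\zeta_k=(g_{k+1},u_k)$ is stationary, and $H(\zeta_0)<\infty$. Therefore
\begin{align*}
I(U,\omega_n;T^n\omega)&\le I(\zeta_0,\ldots,\zeta_{n-1};\zeta_n,\zeta_{n+1},\ldots)\\
&=H(\zeta_0,\ldots,\zeta_{n-1})-nH(\zeta_0\mid\zeta_1,\zeta_2,\ldots).
\end{align*}
This is $o(n)$, because $H(\zeta_0\mid\zeta_1,\zeta_2,\ldots)$ is the entropy rate of the process.

Combining the two steps and letting $n\to\infty$ gives $a\le h_\mu(Y)$.
\end{proof}

\subsection{Intervals of entropy values}

\begin{proof}[Proof of Proposition \ref{prop:principle}]
We first construct an ergodic space that is maximal below $t$. Let $X_0$ be a point. Suppose that $X_i$ is ergodic and $h_\mu(X_i)\le t$. Let $s_i$ be the supremum of the entropies of those ergodic extensions of $X_i$ whose entropy is at most $t$. Choose such an extension $X_{i+1}$ with $h_\mu(X_{i+1})\ge s_i-2^{-i}$.

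By Lemma \ref{lem:ergodic}(4), the inverse limit $X$ is ergodic and $h_\mu(X)\le t$. An ergodic extension of $X$ with entropy at most $t$ extends every $X_i$, so its entropy is at most $s_i\le h_\mu(X)+2^{-i}$ for all $i$. Thus
\begin{equation}\label{eq:maximal}
\text{no ergodic extension of $X$ has entropy in }(h_\mu(X),t].
\end{equation}

Suppose that $h_\mu(X)<t$. Choose $Y=Y_j$, with measure $\eta$, such that
$$ h_\mu(Y)\le t-h_\mu(X),\qquad h_\mu(\partial Y)>t . $$
We claim that if $W$ is any extension of $X$ with $h_\mu(W)=h_\mu(X)$, then also $h_\mu(W\join Y)=h_\mu(X)$.

Assume first that $W$ is ergodic. Almost every ergodic component of $W\join Y$ is an extension of $X$, and by Theorem \ref{thm:subadditive} its entropy is at most $t$. By \eqref{eq:maximal} its entropy equals $h_\mu(X)$, and averaging proves the claim.

In general, let $(w,y)$ be a sample of $W\join Y$, and let $z$ be the ergodic component of $w$. Almost every component $W^z$ extends $X$, so its entropy is at least $h_\mu(X)$. These entropies have average $h_\mu(X)$, so almost all of them equal $h_\mu(X)$. The variable $z$ is independent of $\omega$, and conditionally on $z$ the pair $(w,y)$ is a sample of $W^z\join Y$. By the ergodic case,
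$$ h_\mu(W\join Y)=I(g_1;w,y\mid z)=h_\mu(X). $$

Applying the claim repeatedly, we find that $X\join Y\join\cdots\join Y$ has entropy $h_\mu(X)$ for any number of copies of $Y$. Let $y^1,y^2,\ldots$ be samples of $Y$ which are conditionally independent given $\omega$. Then $I(g_1;y^1,\ldots,y^k)\le h_\mu(X)$ for all $k$. By the law of large numbers, $\eta_\omega$ is almost surely a function of the sequence $(y^k)$. Hence
$$ h_\mu(\partial Y)=I(g_1;\eta_\omega)\le I(g_1;y^1,y^2,\ldots)\le h_\mu(X)<t , $$
which contradicts the choice of $Y$. So $h_\mu(X)=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Since $\mu$-boundaries are ergodic, each of (1) and (2) implies that there is no gap. Conversely, suppose that $Y_j$ are ergodic and $0<h_\mu(Y_j)\to0$. By \eqref{eq:partial}, all the numbers $h_\mu(\partial Y_j)$ are positive. If they tend to zero, then (2) holds. Otherwise (1) holds, by Proposition \ref{prop:principle}.

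If the Poisson boundary has no proper non-trivial factor, then $h_\mu(\partial Y_j)=\rwe$ for all $j$. The proposition realizes $[0,\rwe)$, and the Poisson boundary realizes the endpoint.
\end{proof}

\subsection{Small actions from cocycles}

Let $\pi$ be an orthogonal representation of $G$ on a separable real Hilbert space $\Hil$. Recall that $\pi$ is \define{weakly mixing} if it has no non-zero finite dimensional subrepresentation, or equivalently, if $\pi\otimes\pi$ has no non-zero invariant vector.

\begin{definition}\label{def:admissible}
A cocycle $b:G\to\Hil$ is \define{admissible} for $\mu$ if the following hold.
\begin{enumerate}
\item The representation $\pi$ is weakly mixing.
\item There is $\kappa<\infty$ such that $\E\|b(Z_n)\|^2\le\kappa n$ for all $n$.
\item There is a countable $\pi$-invariant set $V\subset\Hil$ with dense span, such that the limit
$$ \Phi(v)=\lim_{n\to\infty}\ip{b(Z_n)}{v} $$
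exists in $\R$ almost surely for every $v\in V$.
\end{enumerate}
\end{definition}

We regard $V$ as part of the data. We embed $\Hil$ in the Polish space $\R^V$ by taking inner products. The representation extends to $\R^V$ by $(\pi(g)y)(v)=y(\pi(g)^{-1}v)$, and we let $G$ act on $\R^V$ by the affine maps
$$ g\cdot y=b(g)+\pi(g)y . $$
The cocycle identity gives $\Phi(\omega)=g_1\cdot\Phi(T\omega)$. So the law of $\Phi$ is a $\mu$-boundary, which we denote by $B_b$.

\begin{prop}\label{prop:noise}
Let $b$ be admissible. For every $\sigma>0$ there is an ergodic stationary space $Y_\sigma$ with
$$ h_\mu(Y_\sigma)\le\frac{\kappa}{2\sigma^2},\qquad h_\mu(\partial Y_\sigma)=h_\mu(B_b). $$
\end{prop}

\begin{proof}
Let $\gamma$ be the centered Gaussian measure on $\R^V$ with covariance $\sigma^2\ip{v}{v'}$. It is invariant under the linear action $\pi$. It is also ergodic for this action, because $\pi$ is weakly mixing \cite[Chapter 2]{KL}. Let $w$ have law $\gamma$ and be independent of $\omega$. We define $Y_\sigma$ to be $\R^V$, with the affine action and the law of
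$$ y=\Phi+w . $$
The conditional law of $y$ given $\omega$ is the translate $\eta_\omega$ of $\gamma$ by $\Phi(\omega)$, and it satisfies $\eta_\omega=g_1\eta_{T\omega}$. So $Y_\sigma$ is stationary, and $y$ is a sample of it. Since $\eta_\omega$ and $\Phi(\omega)$ determine each other, $h_\mu(\partial Y_\sigma)=h_\mu(B_b)$.

Next we check ergodicity. Let $\psi(\omega,w)=1_E(\Phi(\omega)+w)$ for an invariant set $E$, and let $\bar\psi(w)=\E[\psi\mid w]$. Invariance gives $\psi(\omega,w)=\psi(T^n\omega,\pi(Z_n)^{-1}w)$, so
$$ \E[\psi\mid\omega_n,w]=\bar\psi(\pi(Z_n)^{-1}w). $$
This martingale converges to $\psi$, and its $L^2$ norm does not depend on $n$. Hence it is constant in $n$. It follows that $\psi=\bar\psi(w)$ and that $\bar\psi$ is $\pi$-invariant. So $\psi$ is almost surely constant.

To bound the entropy, we stop the walk at time $n$. Put
$$ y^{(n)}=b(Z_n)+w,\qquad a_n=I(g_1;y^{(n)}). $$
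For $0\le k<n$ we have
$$ Z_k^{-1}\cdot y^{(n)}=b(g_{k+1}\cdots g_n)+\pi(Z_k)^{-1}w . $$
So the pair $(g_{k+1},Z_k^{-1}\cdot y^{(n)})$ is independent of $\omega_k$, and has the law of $(g_1,y^{(n-k)})$. By the chain rule,
$$ I(\omega_n;y^{(n)})=\sum_{k=0}^{n-1}I(g_{k+1};y^{(n)}\mid\omega_k)=a_1+\cdots+a_n . $$
By the Cameron--Martin formula, the translate of $\gamma$ by $u\in\Hil$ has relative entropy $\|u\|^2/(2\sigma^2)$ with respect to $\gamma$. Therefore
$$ I(\omega_n;y^{(n)})\le\E\,D\big(\mathrm{law}(y^{(n)}\mid\omega_n)\,\|\,\gamma\big)=\frac{\E\|b(Z_n)\|^2}{2\sigma^2}\le\frac{\kappa n}{2\sigma^2}. $$
Thus $\liminf a_n\le\kappa/(2\sigma^2)$. Finally, $y^{(n)}\to y$ almost surely in $\R^V$. By lower semi-continuity, $h_\mu(Y_\sigma)=I(g_1;y)\le\liminf a_n$.
\end{proof}

\begin{cor}\label{cor:cocycle}
If $b$ is admissible, then all of $[0,h_\mu(B_b)]$ is realized.
\end{cor}

\begin{proof}
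Apply Proposition \ref{prop:principle} to the spaces $Y_\sigma$ with $\sigma\to\infty$. The right endpoint is realized by $B_b$.
\end{proof}

\subsection{Examples: non-amenable representations and lamplighter groups}

\begin{proof}[Proof of Theorem \ref{thm:cohomology}]
We may replace the representation $\pi$ by its restriction to the closed span of $b(G)$, which is separable. The representation $\pi\otimes\pi$ has no almost invariant vectors. Hence $\pi$ has none either, and $\pi$ is weakly mixing.

Let $\tau$ be $\pi$ or $\pi\otimes\pi$, and put $\tau(\mu)=\sum_g\mu(g)\tau(g)$. Since $\mu$ is generating, there is $c>0$ such that
$$ \ip{(1-\tau(\mu))u}{u}=\frac12\sum_g\mu(g)\|\tau(g)u-u\|^2\ge c\|u\|^2 $$
for all $u$. So $1-\tau(\mu)$ is invertible.

Replace $b(g)$ by $b(g)+\pi(g)u-u$, where $u=(1-\pi(\mu))^{-1}\E[b(g_1)]$. The new cocycle is non-zero and square integrable, and it satisfies $\E[b(g_1)]=0$. Now
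$$ b(Z_n)=\sum_{k=0}^{n-1}\pi(Z_k)b(g_{k+1}) $$
is a martingale, and $\E\|b(Z_n)\|^2=n\,\E\|b(g_1)\|^2$. With $\tau=\pi\otimes\pi$ and $q=\E[b(g_1)\otimes b(g_1)]$, we have for every vector $v$
\begin{align*}
\E\ip{b(Z_n)}{v}^2&=\sum_{k=0}^{n-1}\ip{\tau(\mu)^kq}{v\otimes v}\\
&=\ip{(1-\tau(\mu)^n)(1-\tau(\mu))^{-1}q}{v\otimes v}.
\end{align*}
This is bounded in $n$, so $\ip{b(Z_n)}{v}$ converges almost surely and in $L^2$. Thus $b$ is admissible, with $V$ any countable dense invariant set.

The vector $b(g_1)$ has mean zero and is not almost surely zero. So for some $v\in V$, the variable $\E[\Phi(v)\mid g_1]=\ip{b(g_1)}{v}$ is not constant. Hence $h_\mu(B_b)=I(g_1;\Phi)>0$, and Corollary \ref{cor:cocycle} completes the proof.
\end{proof}

For lamplighter groups, $B_b$ will be the space of final lamp configurations. The Poisson boundary of wreath products is described in great generality by Frisch and Silva \cite{FS}. We include a direct argument for the case that we need.

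\begin{proof}[Proof of Theorem \ref{thm:lamplighter}]
If the projected walk on $Q$ is Liouville, the statement is \cite[Theorem 1.3]{HY}. So assume that the projected walk has positive entropy.

We write elements of $G$ as $(f,q)$, with product $(f,q)(f',q')=(f\cdot qf',qq')$, where $(qf')(z)=f'(q^{-1}z)$. For the standard generators, the word length $|(f,q)|$ bounds $|q|$, the size of the support of $f$, and the length of each point of that support.

Let $Z_n=(f_n,q_n)$. Balls in $Q$ grow at most exponentially and the entropy is positive, so the speed $\ell=\lim|q_n|/n$ is positive. Also, $|g_n|/n\to0$ almost surely. Hence, almost surely,
\begin{equation}\label{eq:clock}
\text{the lamps changed at step $k$ are at distance $(\ell+o(1))k$ from $e$.}
\end{equation}
In particular, $f_n$ converges pointwise to a configuration $f_\infty$.

The group $G$ acts transitively on the infinite set $Q\times A$ by $(f,q)(z,a)=(qz,f(qz)a)$. So its representation on $\ell^2(Q\times A)$ is weakly mixing. The element $g=(f,q)$ maps $O=Q\times\{e\}$ to the graph of $f$. Therefore
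$$ b(g)=1_{gO}-1_O $$
is a cocycle with $\|b(g)\|^2\le2|g|$. It is admissible, with $V$ the standard basis, and $\Phi$ and $f_\infty$ determine each other. By Corollary \ref{cor:cocycle}, it remains to show that $h_\mu(B_b)=\rwe$.

The law of $f_\infty$ is stationary, hence quasi-invariant, so $f_\infty(e)$ is not almost surely constant. The lamp $f_\infty(q_n)$ is the product of $f_n(q_n)$ and an independent copy of $f_\infty(e)$. Thus there is $c>0$ such that $\Pr[f_\infty(q_n)\ne e]\ge c$ for all $n$.

Fix $\eps\in(0,1)$. Let $n'=n+\lceil\eps n\rceil$, and let $Q_n$ be the ball of radius $(1+\eps/2)\ell n$ in $Q$. By \eqref{eq:clock} and the law of large numbers, the following hold with probability tending to one.
\begin{itemize}
\item The point $q_n$ and the support of $f_n$ lie in $Q_n$, and $f_{n'}=f_\infty$ on $Q_n$.
\item The support of $f_\infty$ has at most $n^2$ points in $Q_n$.
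\item The element $Z_n^{-1}Z_{n'}=(\psi,q')$ has length at most $2\eps n\,\E|g_1|$.
\end{itemize}
On this event $f_n$ equals $f_\infty\cdot(q_n\psi)^{-1}$ on $Q_n$, and is trivial elsewhere. So $Z_n$ is determined by $f_\infty$, $q_n$ and $Z_n^{-1}Z_{n'}$. If moreover $f_\infty(q_n)\ne e$, then $f_\infty$ leaves at most $n^2$ choices for $q_n$.

Consequently, with probability at least $c-o(1)$, the element $Z_n$ lies in a set determined by $f_\infty$ of size at most $e^{C\eps n}$, where $C$ does not depend on $\eps$. Lemma \ref{lem:criterion} gives $h_\mu(B_b)\ge\rwe-C\eps$, and we let $\eps\to0$.
\end{proof}

\section{Full realization for groups with positive first $\ell^2$-Betti number}

In this section $G$ is finitely generated and non-amenable, and $\mu$ is generating with $\E|g_1|<\infty$. The moment condition implies that $H(\mu)<\infty$.

\subsection{Limits of functions of finite energy}

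Fix $1<p<\infty$, and let $(\lambda(g)u)(x)=u(g^{-1}x)$ denote left translation of functions on $G$. Since $G$ is non-amenable and $\mu$ is generating, the operator $\lambda(\mu)=\sum_g\mu(g)\lambda(g)$ has spectral radius less than one on $\ell^2(G)$ \cite{DG}. It has norm one on $\ell^1(G)$ and on $\ell^\infty(G)$. By interpolation, there are $C_0<\infty$ and $\rho<1$ such that
\begin{equation}\label{eq:decay}
\|\lambda(\mu)^ku\|_p\le C_0\rho^k\|u\|_p\qquad(u\in\ell^p(G),\ k\ge0).
\end{equation}

Fix $f\in\Dir^p(G)$, and define functions $\beta(g)$ on $G$ by
$$ \beta(g)(x)=f(x^{-1}g)-f(x^{-1}). $$
Then $\beta(gh)=\beta(g)+\lambda(g)\beta(h)$, and $\beta(s)\in\ell^p(G)$ for $s\in S$. So $\|\beta(g)\|_p$ is at most a constant times $|g|$, and
$$ L:=\E\|\beta(g_1)\|_p<\infty . $$
We have $\beta(Z_n)=\sum_{k=0}^{n-1}\Delta_k$, where $\Delta_k=\lambda(Z_k)\beta(g_{k+1})$.

\begin{lemma}\label{lem:convergence}
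The series $\Psi(x)=\sum_{k\ge0}\Delta_k(x)$ converges almost surely and in $L^1$ for every $x\in G$, and the function $x\mapsto\E[\Psi(x)]$ is in $\ell^p(G)$. Moreover, there is $C_1<\infty$ such that for every finite non-empty set $K\subset G$,
\begin{equation}\label{eq:sparse}
\E\|1_K\Psi\|_p\le C_1(1+\log|K|).
\end{equation}
\end{lemma}

\begin{proof}
Let $u(x)=\E|\beta(g_1)(x)|$, so that $\|u\|_p\le L$. Since $Z_k$ and $g_{k+1}$ are independent,
$$ \E|\Delta_k(x)|=(\lambda(\mu)^ku)(x). $$
By \eqref{eq:decay}, the sum of these functions over $k$ belongs to $\ell^p(G)$. This proves the first sentence of the lemma. It also gives $\E|\Delta_k(x)|\le C_0L\rho^k$ for all $x$.

On the other hand, $\E\|\Delta_k\|_p=L$. So for every $N\ge0$,
\begin{align*}
\E\|1_K\Psi\|_p&\le\sum_{k<N}\E\|\Delta_k\|_p+\sum_{k\ge N}\sum_{x\in K}\E|\Delta_k(x)|\\
&\le NL+\frac{C_0L}{1-\rho}|K|\rho^N .
\end{align*}
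Taking the least $N$ with $|K|\rho^N\le1$ proves \eqref{eq:sparse}.
\end{proof}

It follows that the limits $F_x=\lim f(xZ_n)$ exist, and that
\begin{equation}\label{eq:F}
F_x=f(x)+\Psi(x^{-1}).
\end{equation}
They satisfy $F_x(\omega)=F_{xg_1}(T\omega)$. So the law of $F=(F_x)_{x\in G}$ is a $\mu$-boundary for the shift action $(gF)_x=F_{xg}$ on $\R^G$. We denote it by $B_f$.

\subsection{Locating the walk}

By \eqref{eq:sparse}, the function $\Psi$ is large at few points. We now show that $Z_n$ is often one of them.

\begin{lemma}\label{lem:large}
If $f\notin\ell^p(G)+\R$, then there is $c>0$ such that
$$ \Pr[\,|\Psi(Z_n)|\ge c\,]\ge c\qquad\text{for all }n. $$
\end{lemma}

\begin{proof}
Suppose that $F_e$ is almost surely equal to a constant $a$. For each $x\in G$ there is $k$ with $\Pr[Z_k=x]>0$, and conditionally on this event $F_e$ has the law of $F_x$. So $F_x=a$ almost surely for all $x$. By \eqref{eq:F} we get $\E[\Psi(x^{-1})]=a-f(x)$. Lemma \ref{lem:convergence} then gives $f-a\in\ell^p(G)$, contrary to the assumption.

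Hence $\Psi(e)=F_e-f(e)$ is not almost surely constant. The support of its law contains two points, so there is $c>0$ such that
$$ \Pr[\,|r+\Psi(e)|\ge c\,]\ge c\qquad\text{for all }r\in\R. $$
Let $\Psi'$ be the function $\Psi$ computed from $T^n\omega$. It is independent of $Z_n$, and $\Psi=\beta(Z_n)+\lambda(Z_n)\Psi'$. Evaluating at the point $Z_n$ gives
$$ \Psi(Z_n)=\beta(Z_n)(Z_n)+\Psi'(e). $$
The first term is a function of $Z_n$, so the lemma follows by conditioning on $Z_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
The existence of the limits was shown above. Assume that $f\notin\ell^p(G)+\R$, and let $c$ be as in Lemma \ref{lem:large}. Let $K_n$ be the ball in $G$ of radius $3n\,\E|g_1|/c$. By Markov's inequality, $\Pr[Z_n\notin K_n]\le c/3$.

Since $\log|K_n|=O(n)$, the bound \eqref{eq:sparse} and Markov's inequality give a constant $C_2$ such that
$$ \Pr[\,\|1_{K_n}\Psi\|_p>C_2n\,]\le c/3\qquad(n\ge1). $$
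If $\|1_{K_n}\Psi\|_p\le C_2n$, let
$$ \Gamma_n=\{x\in K_n:|\Psi(x)|\ge c\}, $$
and otherwise let $\Gamma_n$ be empty. By \eqref{eq:F}, the set $\Gamma_n$ is a function of $F$. It has at most $(C_2n/c)^p$ elements, and $\Pr[Z_n\in\Gamma_n]\ge c/3$.

So Lemma \ref{lem:criterion} applies with every $\delta>0$, and $h_\mu(B_f)=\rwe$. Therefore $B_f$ is the Poisson boundary.
\end{proof}

\subsection{Full realization}

We use the following standard consequences of the hypothesis of Theorem \ref{thm:main}. If the first $\ell^2$-Betti number of a finitely generated group $G$ is positive, then $G$ is non-amenable \cite{CG}, and there is a function $f\in\Dir^2(G)$ which is not in $\ell^2(G)+\R$ \cite{BV}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Hil=\Dir^2(G)/\R$, with the norm
$$ \|v\|^2=\sum_{x\in G}\sum_{s\in S}|v(xs)-v(x)|^2 . $$
This is a separable Hilbert space, on which $G$ acts orthogonally by left translation. Taking gradients embeds this representation $\pi$ in $\ell^2(G\times S)$. As $G$ is infinite, $\pi$ is weakly mixing.

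Summing along a geodesic and applying the Cauchy--Schwarz inequality gives $|v(g)-v(e)|^2\le|g|\,\|v\|^2$. So there is a unique $b(g)\in\Hil$ with
$$ \ip{b(g)}{v}=v(g)-v(e)\qquad(v\in\Hil), $$
and it satisfies $\|b(g)\|^2\le|g|$. Since $\ip{\pi(g)b(h)}{v}=v(gh)-v(g)$, the map $b$ is a cocycle. Furthermore,
$$ \E\|b(Z_n)\|^2\le\E|Z_n|\le n\,\E|g_1| . $$

Let $f\in\Dir^2(G)\setminus(\ell^2(G)+\R)$, and let $V\subset\Hil$ be a countable dense invariant set that contains the class of $f$. By the first part of Theorem \ref{thm:dirichlet}, the sequence $\ip{b(Z_n)}{v}=v(Z_n)-v(e)$ converges almost surely for every $v\in V$. Hence $b$ is admissible.

For $x\in G$ we have $\Phi(\pi(x)^{-1}f)=F_x-f(x)$, so $\Phi$ determines $F$. By the second part of Theorem \ref{thm:dirichlet},
$$ h_\mu(B_b)\ge h_\mu(B_f)=\rwe . $$
Corollary \ref{cor:cocycle} now shows that all of $[0,\rwe]$ is realized.
\end{proof}

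\begin{thebibliography}{99}

\bibitem{ALP} A. Ancona, R. Lyons and Y. Peres, \emph{Crossing estimates and convergence of Dirichlet functions along random walk and diffusion paths}, Ann. Probab. \textbf{27} (1999).

\bibitem{AIM} Y. Arano, Y. Isono and A. Marrakchi, \emph{Ergodic theory of affine isometric actions on Hilbert spaces}, Geom. Funct. Anal. \textbf{31} (2021).

\bibitem{BS} U. Bader and Y. Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. \textbf{163} (2006).

\bibitem{Bekka} M. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. \textbf{100} (1990).

\bibitem{BV} M. Bekka and A. Valette, \emph{Group cohomology, harmonic functions and the first $L^2$-Betti number}, Potential Anal. \textbf{6} (1997).

\bibitem{BP} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003).

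\bibitem{Bowen} L. Bowen, \emph{Random walks on random coset spaces with applications to Furstenberg entropy}, Invent. Math. \textbf{196} (2014).

\bibitem{BHT1} L. Bowen, Y. Hartman and O. Tamuz, \emph{Property (T) and the Furstenberg entropy of nonsingular actions}, Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem{BHT2} L. Bowen, Y. Hartman and O. Tamuz, \emph{Generic stationary measures and actions}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{BO} J. Brieussel and H. Oppelmayer, \emph{Continuity of Furstenberg entropy on Bowen Poisson bundles}, arXiv:2610.29561.

\bibitem{BZ} J. Brieussel and T. Zheng, \emph{Furstenberg entropy spectra of stationary actions of semisimple Lie groups}, arXiv:2307.01495.

\bibitem{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986).

\bibitem{Danilenko} A. I. Danilenko, \emph{Furstenberg entropy values for nonsingular actions of groups without property (T)}, arXiv:1512.05139.

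\bibitem{Derriennic} Y. Derriennic, \emph{Quelques applications du th\'eor\`eme ergodique sous-additif}, Ast\'erisque \textbf{74} (1980).

\bibitem{DG} Y. Derriennic and Y. Guivarc'h, \emph{Th\'eor\`eme de renouvellement pour les groupes non moyennables}, C. R. Acad. Sci. Paris \textbf{277} (1973).

\bibitem{DF} S. Dodds and A. Furman, \emph{Quotients of Poisson boundaries, entropy, and spectral gap}, arXiv:2504.09926.

\bibitem{DE} P. Dupuis and R. S. Ellis, \emph{A weak convergence approach to the theory of large deviations}, Wiley, 1997.

\bibitem{FS} J. Frisch and E. Silva, \emph{The Poisson boundary of wreath products}, arXiv:2310.10160.

\bibitem{FG} H. Furstenberg and E. Glasner, \emph{Stationary dynamical systems}, Contemp. Math. \textbf{532} (2010).

\bibitem{Gournay} A. Gournay, \emph{Boundary values, random walks, and $\ell^p$-cohomology in degree one}, Groups Geom. Dyn. \textbf{9} (2015).

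\bibitem{Gray} R. M. Gray, \emph{Entropy and information theory}, second edition, Springer, 2011.

\bibitem{HT} Y. Hartman and O. Tamuz, \emph{Furstenberg entropy realizations for virtually free groups and lamplighter groups}, J. Anal. Math. \textbf{126} (2015).

\bibitem{HY} Y. Hartman and A. Yadin, \emph{Furstenberg entropy of intersectional invariant random subgroups}, arXiv:1701.08350.

\bibitem{Kaimanovich} V. A. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. \textbf{152} (2000).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983).

\bibitem{Karlsson} A. Karlsson, \emph{Boundaries and random walks on finitely generated infinite groups}, Ark. Mat. \textbf{41} (2003).

\bibitem{KL} D. Kerr and H. Li, \emph{Ergodic theory: independence and dichotomies}, Springer, 2016.

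\bibitem{LO} W. L\"uck and D. Osin, \emph{Approximating the first $L^2$-Betti number of residually finite groups}, J. Topol. Anal. \textbf{3} (2011).

\bibitem{Nevo} A. Nevo, \emph{The spectral theory of amenable actions and invariants of discrete groups}, Geom. Dedicata \textbf{100} (2003).

\bibitem{NZ} A. Nevo and R. J. Zimmer, \emph{Rigidity of Furstenberg entropy for semisimple Lie group actions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).

\bibitem{OT} D. Osin and A. Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. \textbf{355} (2013).

\bibitem{RGY} L. Ron-George and A. Yadin, \emph{Full realization of ergodic IRS entropy in $SL_2(\Z)$ and free groups}, arXiv:2106.10172.

\bibitem{Shamov} A. Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. \textbf{270} (2016).

\bibitem{VW} S. Vaes and J. Wahl, \emph{Bernoulli actions of type $\mathrm{III}_1$ and $L^2$-cohomology}, Geom. Funct. Anal. \textbf{28} (2018).

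\end{thebibliography}

\end{document}
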